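# Permanents at Depth Four

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, in characteristic $0$, homogeneous depth four circuits for the $n\times n$ permanent have size $n^{\Omega(\sqrt n)}$. An exponent of larger order would separate VP from VNP. We also prove, in every characteristic other than $2$, the conjecture of Gupta, Kamath, Kayal and Saptharishi that the permanent has superpolynomially more shifted partial derivatives than the determinant. The gap is in fact exponential.

## I. INTRODUCTION.

Valiant showed in 1979 that the permanent is complete for the class VNP in characteristic other than $2$, and he conjectured that it has no arithmetic circuits of polynomial size [V]. Agrawal and Vinay [AV], Koiran [Ko] and Tavenas [T] later reduced this conjecture to a question about depth four. If the $n\times n$ permanent has circuits of polynomial size, then it has homogeneous depth four circuits of size $n^{O(\sqrt n)}$, even with bottom degree at most $\sqrt n$.

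Gupta, Kamath, Kayal and Saptharishi [GKKS] proved the lower bound $2^{\Omega(\sqrt n)}$ for such circuits, for the permanent and the determinant alike. The missing logarithm in the exponent was then obtained for other polynomials, first with bounded bottom degree [KSS, FLMS] and then without it [KLSS, KS]. Completeness does not transfer these bounds to the permanent, because it enlarges the matrix polynomially. As far as we know, the bound of [GKKS] for the permanent itself has not been improved.

We now fix notation. Let $F$ be a field, $M=(x_{ij})$ the generic $n\times n$ matrix, $R=F[x_{ij}]$ and $N=n^2$. A *depth four expression* for $f\in R$ is an identity
$$f=\sum_{i=1}^{s}\prod_j Q_{ij},\qquad Q_{ij}\in R .$$
Its *top fan-in* is $s$, its *bottom degree* is $\max\deg Q_{ij}$, and its *formal degree* is $\max_i\sum_j\deg Q_{ij}$. Its *size* is the larger of $s$ and the number of distinct monomials in the $Q_{ij}$. A homogeneous $\Sigma\Pi\Sigma\Pi$ circuit for $\operatorname{per}M$ gives an expression of formal degree $n$ whose size is at most that of the circuit.

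The bound of [GKKS] uses Kayal's *shifted partial derivatives* [Ka]. Let $\Gamma_{k,\ell}(f)$ be the dimension of the span of all products $\mu\,\partial f$, where $\mu$ is a monomial of degree at most $\ell$ and $\partial$ is a partial derivative of order $k$. For $f=\operatorname{per}M$, this is the dimension of the ideal of $(n-k)\times(n-k)$ subpermanents in degrees at most $n-k+\ell$. Minors form a Gröbner basis, while Laubenbacher and Swanson [LS] showed that the $2\times2$ subpermanents do not. Motivated by this difference, the authors of [GKKS] conjectured that
$$\Gamma_{k,\ell}(\operatorname{per}M)\,/\,\Gamma_{k,\ell}(\det M)$$
is superpolynomial in $n$ for suitable $k$ and $\ell$. The ratio is $1$ in characteristic $2$, so from here on $2$ is invertible in $F$.

The closest recent work is that of Xie [X] who, following [BCMV], determined the dimensions of permanental varieties. That result governs the quotient rings as $\ell\to\infty$, where the ratio tends to $1$. We do not use it.

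We prove the conjecture in a sharp form. The ratio never exceeds $\binom nk^2$, and we show that it reaches $\binom nk^{2-o(1)}$ whenever $1\le k=o(n)$. When $k$ is a small multiple of $n$, it reaches $2^{\Omega(n)}$. Next we consider expressions for $\operatorname{per}M$ of formal degree $O(n)$. We show that bottom degree $t$ forces top fan-in $t^{\Omega(n/t)}$, which is $n^{\Omega(\sqrt n)}$ for $t=\sqrt n$. Finally, in characteristic $0$, we obtain size $n^{\Omega(\sqrt n)}$ with no condition on the bottom degree. These bounds meet the threshold of [T] but do not pass it, so they say nothing about unrestricted circuits.

Our starting point is the calculation by which Laubenbacher and Swanson find monomials in permanental ideals. We use it to build a small matrix, in the tradition of Valiant's gadgets, in which one derivative chooses among many distant sets of columns. Thus the factor $2$ that separates the ideals of $2\times 2$ permanents and minors also supplies the missing logarithm.

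## II. SELECTING SUBPERMANENTS.

In this section we construct the specializations of $M$ used in the rest of the paper. For a matrix with rows $(a,b,c)$ and $(x,y,z)$, the proof of [LS, Lemma 2.1] amounts to the identity
$$c(ay+bx)+b(az+cx)-a(bz+cy)=2bcx .$$
The corresponding combination of minors is zero. So if $a\neq0$ and the two minors through the first column vanish, then the third vanishes too. If instead the two permanents through the first column vanish, then the third equals $-2bcx/a$. For example, the only nonzero $2\times2$ subpermanents of
$$\begin{pmatrix}1&1&1&-1\\1&1&-1&1\end{pmatrix}$$
are those on columns $\{1,2\}$ and $\{3,4\}$.

To work with such matrices, attach a *symbol* to each column. Symbols commute and have square zero, and a row is a linear form in them. The coefficients of a product of rows are then the maximal subpermanents of those rows. The example above reads as follows.

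**Lemma 2.1.** *For distinct symbols $z_1,\dots,z_4$, the element $z_1z_2+z_3z_4$ is a product of two rows with entries in $F$.*

*Proof.* We have $(z_1+z_2)^2-(z_3-z_4)^2=2z_1z_2+2z_3z_4$. Factor the left side and divide by $2$. ∎

We say that a form $\Phi$ in a set of *outer* symbols is *realized with $g$ rows* if there are new *inner* symbols and $g$ rows whose product is
$$\Phi\cdot(\text{product of all inner symbols})+(\text{terms missing some inner symbol}).$$
Realizations with disjoint sets of inner symbols can be multiplied. We can also pass to the coefficient of a product of outer symbols, by declaring those symbols inner.

**Lemma 2.2.** *Let $\mu_1,\dots,\mu_w$ be squarefree monomials of degree $h\ge1$ in outer symbols, and let $p_1,\dots,p_w$ be further outer symbols. Then*
$$\sum_{i=1}^w\mu_i\prod_{j\ne i}p_j$$
*is realized with $(2w+1)h$ rows with entries in $F$.*

*Proof.* Write $\mu_i=z_{i1}\cdots z_{ih}$. Introduce inner symbols $u_{ia}$ for $1\le a\le h$, inner symbols $p_{ia}$ for $1\le a<h$, and one more inner symbol $p_*$. Put $p_{i0}=p_i$ and $p_{ih}=p_*$. By Lemma 2.1,
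$$\prod_{i=1}^w\prod_{a=1}^h\bigl(p_{i,a-1}u_{ia}+p_{ia}z_{ia}\bigr)\cdot\prod_{a=1}^h\bigl(u_{1a}+\dots+u_{wa}\bigr)$$
is a product of $(2w+1)h$ rows.

Consider a term of its expansion that contains each inner symbol exactly once. For $1\le a<h$, the symbol $p_{ia}$ occurs only in the second summand of factor $(i,a)$ and in the first summand of factor $(i,a+1)$. Hence, for each $i$, the term takes either all $h$ first summands or all $h$ second summands. Since $p_*$ occurs once, exactly one index $i$ takes the second summands. The last $h$ factors must then supply $u_{i1},\dots,u_{ih}$. The outer part of this term is $\mu_i\prod_{j\neq i}p_j$, and each $i$ gives exactly one such term. ∎

Now let $k,m\ge1$, $L=2km$ and $r\ge L$. Let $X$ be an $r\times(r+L)$ matrix in which $2L$ of the columns are labelled $(a,0)$ and $(a,1)$, for $1\le a\le L$. For $\alpha\in\{0,1\}^L$, let $X_\alpha$ be the square matrix obtained by deleting the columns $(a,\alpha_a)$.

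Cut $\alpha$ into $k$ consecutive words $\alpha(1),\dots,\alpha(k)$ of length $2m$. Take a new variable $y_{c,\omega}$ for each $1\le c\le k$ and each $\omega\in\{0,1\}^{2m}$, and set
$$y^\alpha=y_{1,\alpha(1)}\cdots y_{k,\alpha(k)} .$$

**Proposition 2.3.** *Suppose that $n\ge r+9km2^m$. Then there is an $n\times n$ matrix with permanent*
$$\sum_{\alpha\in\{0,1\}^L}y^\alpha\operatorname{per}X_\alpha .$$
*It contains $X$ as a submatrix and each $y_{c,\omega}$ as exactly one entry, and its other entries lie in $F$.*

*Proof.* Put $w=2^m$ and fix $c$. The word $\alpha(c)$ refers to $2m$ pairs of columns. Let $\mu_1,\dots,\mu_w$ be the monomials that pick one symbol from each of the first $m$ pairs, and let $\nu_1,\dots,\nu_w$ be those for the last $m$ pairs. Write $y_{ij}$ for the variable $y_{c,\omega}$ corresponding to $\mu_i\nu_j$.

Take new symbols $q_1,\dots,q_w$ and apply Lemma 2.2 to the monomials $\mu_iq_i$. Multiply by the row $p_1+\dots+p_w$ and declare the $p_i$ inner. This realizes $\sum_i\mu_iq_i$ with $(2w+1)(m+1)+1$ rows. Applying Lemma 2.2 to the $\nu_j$, with new symbols $p'_j$, and adding $w$ more rows, we realize
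$$\Bigl(\sum_i\mu_iq_i\Bigr)\Bigl(\sum_j\nu_j\prod_{j'\ne j}p'_{j'}\Bigr)\prod_{i=1}^w\Bigl(q_i+\sum_jy_{ij}p'_j\Bigr).$$

Declare all $q_i$ and $p'_j$ inner. Suppose a term takes summand $i$ from the first factor and summand $j$ from the second. Among the last $w$ rows, each row $i'\ne i$ must supply $q_{i'}$, and row $i$ must supply $p'_j$. We have therefore realized $\sum_{i,j}y_{ij}\mu_i\nu_j$, and the number of rows used is
$$(2w+1)(2m+1)+w+1\le9mw .$$

The product of these $k$ realizations realizes $\sum_\alpha y^\alpha\prod_a z_{(a,\alpha_a)}$, where $z_{(a,0)},z_{(a,1)}$ are the symbols of the labelled columns. This form has degree $L$, so there are $L$ more rows than inner symbols. Adjoining the $r$ rows of $X$ gives a square matrix. Its permanent is the coefficient of the product of all symbols, which is the asserted sum. An identity block brings the order up to $n$. ∎

## III. HILBERT FUNCTIONS.

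We estimate $\Gamma_{k,\ell}$ from below for the permanent and from above for the determinant. Throughout this section and the next, $\lambda$ is a positive integer and
$$\ell=\lambda N,\qquad H=\binom{N+\ell}{N}.$$
Thus $H$ is the number of monomials of degree at most $\ell$. For $k\le n$, both dimensions lie between $H$ and $\binom nk^2H$, and the same is true for arbitrary $\ell$.

**Lemma 3.1.** *Let $g\in R$ be obtained from $f\in R$ by giving some variables values in $F$. Then $\Gamma_{k,\ell}(g)\le\Gamma_{k,\ell}(f)$, where both are computed in $R$.*

*Proof.* Translating the variables preserves $\Gamma_{k,\ell}$, so we may assume that the values are $0$. Grade $R$ by the degree in the specialized variables. The span of the $\mu\,\partial g$ is a graded subspace. A nonzero homogeneous element of it can be written as $\sum c_i\mu_i\,\partial_ig$, where the $\mu_i$ have the same degree in this grading and no $\partial_i$ involves a specialized variable. This element is the lowest form of $\sum c_i\mu_i\,\partial_if$. The lowest forms of a finite-dimensional space span a space of the same dimension, which gives the inequality. ∎

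The count below, which uses monomials that are far apart, follows [KSS, CM].

**Proposition 3.2.** *Let $k,m,d$ be positive integers with $n\ge km(2d+9\cdot2^m)$. Then*
$$\Gamma_{k,\ell}(\operatorname{per}M)\ge H\left(\frac2{1+2^{-d/\lambda}}\right)^{2km}.$$

*Proof.* Let $L=2km$ and $r=Ld$. Let $X$ be block diagonal with $L$ blocks of size $d\times(d+1)$, in disjoint sets of variables, each of the form
$$\begin{pmatrix}u_1&v_1&&&\\&u_2&v_2&&\\&&\ddots&\ddots&\\&&&u_d&v_d\end{pmatrix}.$$
Label the first and last columns of block $a$ by $(a,0)$ and $(a,1)$. Deleting one of them leaves a triangular block with permanent $v_1\cdots v_d$ or $u_1\cdots u_d$. So $\operatorname{per}X_\alpha$ is a monomial of degree $r$. If $\alpha$ and $\beta$ differ in $h$ places, then the least common multiple of their monomials has degree $r+hd$.

By Proposition 2.3, all these monomials are derivatives of order $k$ of a single specialization of $\operatorname{per}M$. Let $A_\alpha$ be the set of monomials of degree at most $r+\ell$ that are divisible by $\operatorname{per}X_\alpha$. Lemma 3.1 gives $\Gamma_{k,\ell}(\operatorname{per}M)\ge|\bigcup A_\alpha|$.

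We have $|A_\alpha|=H$, and $|A_\alpha\cap A_\beta|$ is the number of monomials of degree at most $\ell-hd$. Hence
$$|A_\alpha\cap A_\beta|\le H\Bigl(\frac{\ell}{N+\ell}\Bigr)^{hd}=H\Bigl(\frac\lambda{\lambda+1}\Bigr)^{hd}\le H\,2^{-hd/\lambda}.$$
By the Cauchy–Schwarz inequality,
$$\Bigl|\bigcup_\alpha A_\alpha\Bigr|\ge\frac{\bigl(\sum_\alpha|A_\alpha|\bigr)^2}{\sum_{\alpha,\beta}|A_\alpha\cap A_\beta|}\ge\frac{(2^LH)^2}{2^LH\,(1+2^{-d/\lambda})^L}.$$
This is the stated bound. ∎

For the determinant we use the theorem of Sturmfels [S] and of Caniglia, Guccione and Guccione [CGG]. In a diagonal term order, the initial ideal of the ideal of $q\times q$ minors of $M$ is generated by the *diagonals* $x_{i_1j_1}\cdots x_{i_qj_q}$, where $i_1<\dots<i_q$ and $j_1<\dots<j_q$.

**Proposition 3.3.** *If $1\le k<n$ and $\lambda\le n/k$, then*
$$\Gamma_{k,\ell}(\det M)\le H\left(\frac{en}{k\lambda}\right)^{2k}.$$

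*Proof.* Put $q=n-k$. As observed in [GKKS], the theorem just quoted shows that $\Gamma_{k,\ell}(\det M)$ is the number of monomials $\mu$ of degree at most $q+\ell$ that are divisible by a diagonal of length $q$.

For each such $\mu$, choose a diagonal dividing it with $\sum_c(i_c+j_c)$ as small as possible. Put $i_0=j_0=0$ and consider the $q$ disjoint rectangles
$$i_{c-1}<i\le i_c,\qquad j_{c-1}<j\le j_c .$$
In each of them only the corner variable $x_{i_cj_c}$ divides $\mu$, since any other could replace it and lower the sum. The $c$-th rectangle has at least $(i_c-i_{c-1}-1)+(j_c-j_{c-1}-1)$ other positions. So $\mu$ avoids $a+b$ variables determined by the diagonal, where $a=i_q-q$ and $b=j_q-q$ lie between $0$ and $k$.

The number of diagonals with given $a$ and $b$ is
$$\binom{q+a-1}a\binom{q+b-1}b\le\frac{n^{a+b}}{a!\,b!}.$$
The quotient of $\mu$ by its diagonal has degree at most $\ell$ and avoids $a+b$ prescribed variables. The number of such quotients is
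$$\binom{N-a-b+\ell}{\ell}\le H\Bigl(\frac N{N+\ell}\Bigr)^{a+b}\le H\lambda^{-a-b}.$$
With $u=n/\lambda\ge k$, we obtain $\Gamma_{k,\ell}(\det M)\le H\bigl(\sum_{a\le k}u^a/a!\bigr)^2$. Finally,
$$\sum_{a\le k}\frac{u^a}{a!}\le\Bigl(\frac uk\Bigr)^k\sum_{a\le k}\frac{k^a}{a!}\le\Bigl(\frac{eu}k\Bigr)^k,$$
which completes the proof. ∎

**Theorem 3.4.** *Let $k\ge1$ and $\tau=n/k\ge36$. There is an $\ell$ such that*
$$\left(\frac{\tau}{3200\,(\log_2\tau)^3}\right)^{2k}\le\frac{\Gamma_{k,\ell}(\operatorname{per}M)}{\Gamma_{k,\ell}(\det M)}\le\binom nk^2\le(e\tau)^{2k}.$$

*Proof.* Only the first inequality needs proof. Let $m\geq 1$ be the largest integer with $18m2^m\le\tau$. Then $m\le\log_2\tau$ and
$$2^m>\frac{\tau}{36(m+1)}\ge\frac{\tau}{72m}.$$
Put $\lambda=\lfloor\tau/(4m^2)\rfloor$ and $d=m\lambda$. Since $\tau\ge4m^2$, we have $\lambda\ge1$ and $\lambda\ge\tau/(8m^2)$. Both $2md$ and $9m2^m$ are at most $\tau/2$, so Proposition 3.2 applies. As $(1+2^{-m})^m\le2$, Propositions 3.2 and 3.3 give
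$$\Gamma_{k,\ell}(\operatorname{per}M)\ge H\,(2^{m-1})^{2k},\qquad\Gamma_{k,\ell}(\det M)\le H\,(8em^2)^{2k}.$$
The ratio is therefore at least $\bigl(\tau/(1152\,e\,m^3)\bigr)^{2k}$, and $1152\,e<3200$. ∎

**Corollary 3.5.** *The conjecture of Gupta, Kamath, Kayal and Saptharishi holds in every characteristic other than $2$. More precisely, as $n\to\infty$:*

1. *the maximum of $\Gamma_{k,\ell}(\operatorname{per}M)/\Gamma_{k,\ell}(\det M)$ over $k\le n$ and $\ell$ is $2^{\Theta(n)}$;*
2. *if $1\le k=o(n)$, then its maximum over $\ell$ is $\binom nk^{2-o(1)}$.*

*Proof.* For $k=\lfloor n/2^{30}\rfloor$, the lower bound in Theorem 3.4 exceeds $4^k$. Since $\binom nk^2\le4^n$ for all $k$, this proves (1). If $\tau\to\infty$, then both ends of the inequality in Theorem 3.4 are $\tau^{(2+o(1))k}$, which proves (2). ∎

*Remark.* Here the permanent and the determinant have the same order. Efremenko, Landsberg, Schenck and Weyman [ELSW] showed that shifted partial derivatives cannot separate the padded permanent of order $n$ from determinants of order greater than $2n^2+2n$. The two results are compatible.

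## IV. BOUNDED BOTTOM DEGREE.

We now apply Proposition 3.2 to depth four expressions. Fix a constant $C\ge1$. The following observation is from [GKKS], and we include its proof because it is used again in Section V.

**Lemma 4.1.** *Let $P$ be a product of polynomials of degree at most $t$ whose degrees add up to at most $Cn$. Put $D=2Cn/t+1$. There is a set of at most $2^D$ polynomials such that every derivative of $P$ of order $k$ is a combination of them with coefficients of degree at most $kt$.*

*Proof.* As long as two factors have degrees adding up to at most $t$, replace them by their product. At the end at most one factor has degree $\le t/2$, so at most $D$ factors remain. Take the products of all subsets of these factors. In each term of the Leibniz expansion at most $k$ factors are differentiated. Their derivatives multiply to a polynomial of degree at most $kt$, and the other factors form one of the chosen products. ∎

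**Theorem 4.2.** *There is a $t_0$, depending only on $C$, with the following property. If $t_0\le t\le n/10$, then every depth four expression for $\operatorname{per}M$ of formal degree at most $Cn$ and bottom degree at most $t$ has top fan-in*
$$s\ge t^{\,n/(50t)} .$$

*Proof.* Let $m$ be the largest integer with $9m2^m\le t$, so that $m\sim\log_2t$ as $t\to\infty$. Put
$$d=\lambda=\lceil4t/m\rceil,\qquad k=\lfloor n/(10t)\rfloor\ge n/(20t).$$
Then $m(2d+9\cdot2^m)\le10t$, so Proposition 3.2 applies. Together with Lemma 4.1 it gives
$$H\,(4/3)^{2km}\le\Gamma_{k,\ell}(\operatorname{per}M)\le s\,2^D\binom{N+\ell+kt}N\le s\,2^DH\Bigl(1+\frac1\lambda\Bigr)^{kt}.$$
The last factor is at most $e^{km/4}$, and $2\ln(4/3)-1/4>0.32$. Hence
$$\ln s\ge0.32\,km-D\ge\frac nt\,(0.016\,m-2C-1).$$
Since $0.016/\ln2>1/50$, the right side exceeds $(n\ln t)/(50t)$ for large $t$. ∎

## V. HOMOGENEOUS CIRCUITS.

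In this section $F$ has characteristic $0$, and we remove the condition on the bottom degree. We follow the plan of Kayal, Limaye, Saha and Srinivasan [KLSS]: set most variables to zero at random, work modulo the squares of the others, and bound a rank by two traces. The new step is the evaluation of these traces for the subpermanents selected by Proposition 2.3. It resembles the calculation of the fourth moment of a Gaussian permanent in [AA].

Let $X$ be a generic $r\times(r+L)$ matrix, labelled as in Section II, and let $E$ be its set of positions. Let $\mathcal M_\alpha$ be the family of the $r!$ subsets of $E$ that support the terms of $\operatorname{per}X_\alpha$. For $G\subseteq E$ put
$$A_G=F[x_v\mid v\in G]/(x_v^2\mid v\in G).$$
Let $f_\alpha\in A_G$ be the image of $\operatorname{per}X_\alpha$ when the variables outside $G$ are set to zero. Write $x^S=\prod_{v\in S}x_v$. For $0\le\ell\le|G|$ define
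$$\rho(G,\ell)=\binom{|G|}\ell^{-1}\dim\operatorname{span}\bigl\{x^Sf_\alpha\ \big|\ S\subseteq G,\ |S|=\ell,\ \alpha\in\{0,1\}^L\bigr\}.$$
Clearly $\rho\le2^L$. We show that this bound is nearly attained on average.

**Lemma 5.1.** *Let $0<p\le1/2$ and $\theta=e^{-L/r}$. Place each element of $E$, independently, in $S$ with probability $\theta p$, in $S^*$ with probability $p$, and otherwise in neither. Put $G=S\cup S^*$. Then*
$$\mathbb E\,\rho(G,|S|)\ge\frac{2^L}{(r+1)\,e^{1/p}} .$$

*Proof.* For given $G$ and $\ell$, let $B$ be the matrix whose rows are the coefficient vectors of the spanning elements above. The entry in row $(S,\alpha)$ and column $T\subseteq G$ is $1$ if $S\subseteq T$ and $T\setminus S\in\mathcal M_\alpha$, and is $0$ otherwise. Since $F$ has characteristic $0$, the rank of $B$ equals that of the real symmetric matrix $K=BB^{\mathsf T}$. Put
$$u_1=\operatorname{tr}K\Big/\binom{|G|}\ell,\qquad u_2=\operatorname{tr}K^2\Big/\binom{|G|}\ell .$$
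Cauchy–Schwarz, applied to the nonzero eigenvalues of $K$, gives $u_1^2\le\rho\,u_2$. A second application, with $G$ and $\ell=|S|$ random, gives
$$(\mathbb Eu_1)^2\le\mathbb E\rho\cdot\mathbb Eu_2 .\tag{1}$$

Conditionally on $G$ and $\ell$, the set $S$ is a uniformly distributed $\ell$-subset of $G$. So $\mathbb Eu_1$ is the expected number of pairs $(\alpha,\mu)$ with $\mu\in\mathcal M_\alpha$ and $\mu\subseteq S^*$. That is,
$$\mathbb Eu_1=2^L\,r!\,p^r.\tag{2}$$

In the same way, $\mathbb Eu_2$ is the expected number of tuples $(\alpha,\beta,S',T,T')$ such that rows $(S,\alpha)$ and $(S',\beta)$ both have a $1$ in columns $T$ and $T'$. Given $S$, such a tuple is determined by $\alpha$, $\beta$ and the four sets
$$\nu=S'\setminus S,\qquad\nu'=S\setminus S',\qquad\sigma=T\setminus(S\cup S'),\qquad\sigma'=T'\setminus(S\cup S').$$
These satisfy
$$\nu\sqcup\sigma,\ \nu\sqcup\sigma'\in\mathcal M_\alpha,\qquad\nu'\sqcup\sigma,\ \nu'\sqcup\sigma'\in\mathcal M_\beta .$$
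Put $j=|\nu|=|\nu'|$ and $q=r-j$. For fixed sets with these properties, the probability that $\nu'\subseteq S$ and $\nu\cup\sigma\cup\sigma'\subseteq S^*$ is at most $\theta^jp^{2j+|\sigma\cup\sigma'|}$.

Suppose that $\alpha$ and $\beta$ differ in $h$ places, so that $X_\alpha$ and $X_\beta$ have $r-h$ common columns. The sets $\sigma$ and $\sigma'$ occupy the same $q$ rows and the same $q$ columns, and these columns are common ones. There are $\binom rq\binom{r-h}q$ choices for these rows and columns, and then at most $j!^2$ choices for $\nu,\nu'$.

If $\pi$ is a random permutation of $q$ letters and $z\ge1$, then
$$\mathbb E\,z^{\operatorname{fix}\pi}=\sum_{i\le q}\frac{(z-1)^i}{i!}\le e^z .$$
Taking $z=1/p$, we get
$$\sum_{\sigma,\sigma'}p^{|\sigma\cup\sigma'|}\le q!^2\,p^{2q}\,e^{1/p}$$
for each choice of rows and columns. Therefore the contribution of $\alpha,\beta,j$ to $\mathbb Eu_2$ is at most
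$$(r!\,p^r)^2\,e^{1/p}\,\theta^j\,\binom{r-h}q\Big/\binom rq .$$

The last quotient is the probability that a random $q$-subset of an $r$-set misses $h$ given elements. It is at most $(j/r)^h$, where $0^0=1$. Summing over $\beta$ gives
$$\theta^j\sum_{h}\binom Lh\Bigl(\frac jr\Bigr)^h=\theta^j\Bigl(1+\frac jr\Bigr)^L\le1 .$$
Summing next over $\alpha$ and $0\le j\le r$, we find
$$\mathbb Eu_2\le2^L(r+1)\,e^{1/p}\,(r!\,p^r)^2 .$$
With (1) and (2), this proves the lemma. ∎

The comparison of ranks at the start of this proof is our only use of characteristic $0$. We do not know whether the next theorem holds in odd characteristic.

**Theorem 5.2.** *Let $F$ have characteristic $0$, let $C\ge1$, and let $n$ be sufficiently large in terms of $C$. Then every depth four expression for $\operatorname{per}M$ of formal degree at most $Cn$ has size at least*
$$n^{\sqrt n/50}.$$
*In particular, this bound holds for every homogeneous depth four circuit computing the $n\times n$ permanent.*

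*Proof.* Put
$$t=\lfloor\sqrt n\rfloor,\qquad r=\lfloor n/2\rfloor,\qquad k=\lfloor r/(10t)\rfloor,\qquad p=n^{-1/4}.$$
Let $m$ be the largest integer with $9m2^m\le t$. Then
$$L=2km\sim\tfrac1{20}\sqrt n\,\log_2n,\qquad r+9km2^m\le r+kt\le n .$$
It suffices to rule out an expression $\sum_i\prod_jQ_{ij}$ of size at most $2^{L/2}$. Suppose that one exists.

Specialize $M$ as in Proposition 2.3, with $X$ generic. Thus the entries of $X$ and the $y_{c,\omega}$ are distinct variables of $M$, and all other variables receive values in $F$. Choose $S$, $S^*$ and $G$ as in Lemma 5.1. Call the choice *good* if both of the following hold:

- (a) every monomial of every $Q_{ij}$ that involves more than $t$ distinct variables of $X$ involves a variable of $X$ outside $G$;
- (b) $|S^*|\le e^{2L/r}|S|$.

Condition (a) fails with probability at most
$$2^{L/2}(2p)^t=2^{-(9/2-o(1))L}.$$
For (b), put $\delta=L/(4r)$, which tends to $0$. The inequalities
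$$|S^*|\le(1+\delta)p|E|,\qquad|S|\ge(1-\delta)\theta p|E|$$
imply (b), because $(1+\delta)/(1-\delta)\le e^{4\delta}$. By Chernoff's bound, the probability that one of them fails is at most
$$2\exp(-\delta^2\theta p|E|/3)\le2\exp(-\theta pL^2/48).$$
Since $\theta pL\to\infty$, the choice is good except with probability at most $2^{-L}$.

Fix a good choice and let $\ell=|S|$. In $A_G[y]$ the expression becomes
$$\sum_\alpha y^\alpha f_\alpha=\sum_i\prod_j\overline Q_{ij}.$$
A surviving monomial of $Q_{ij}$ is squarefree in the variables of $X$. By (a), the $x$-degree of $\overline Q_{ij}$ is therefore at most $\min(t,\deg Q_{ij})$.

Each $f_\alpha$ is a derivative of order $k$ of the left side with respect to the $y$-variables. The proof of Lemma 4.1 applies to these derivatives, with degree replaced by $x$-degree. After setting $y=0$, it yields at most $2^{L/2}2^D$ elements of $A_G$ such that every $f_\alpha$ is a combination of them with coefficients of degree at most $kt$.

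Hence the space defining $\rho(G,\ell)$ lies in the span of these elements multiplied by squarefree monomials of degrees $\ell,\dots,\ell+kt$. For $0\le i\le kt$, condition (b) and the inequality $kt\le r/10$ give
$$\binom{|G|}{\ell+i}\Big/\binom{|G|}\ell\le\Bigl(\frac{|S^*|}{\ell+1}\Bigr)^i\le e^{2Lkt/r}\le e^{L/5}.$$
Now $D=O(\sqrt n)=o(L)$ and $e^{1/5}<2^{0.29}$. So for large $n$ every good choice satisfies
$$\rho(G,\ell)\le2^{L/2+D}\,(kt+1)\,e^{L/5}\le2^{0.8L}.$$

The other choices contribute at most $2^L\cdot2^{-L}=1$ to the expectation, so $\mathbb E\rho\le2^{0.8L}+1$. On the other hand, $1/p=o(L)$ and $\log(r+1)=o(L)$, so Lemma 5.1 gives $\mathbb E\rho\ge2^{L-o(L)}$. This contradiction proves the theorem. ∎
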